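\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\widetilde}
\newcommand{\pmat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
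\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A Converse Theorem Modulo $p$ and $q$-Series from Real-Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that the $q$-series of a two-dimensional mod $p$ Galois representation is algebraic over the field of modular functions if and only if the representation is odd. This follows from a converse theorem for multiplicative $q$-series which assumes no weight, level, or transformation law. As a consequence, Ramanujan's $\sigma$ and the twelve series of Lovejoy and Osburn are transcendental over the modular forms modulo every odd prime.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Andrews, Dyson, and Hickerson \cite{ADH} showed that the coefficients of Ramanujan's series
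\[
\sigma(q):=\sum_{n\ge0}\frac{q^{\frac{n(n+1)}2}}{(1+q)(1+q^2)\cdots(1+q^n)}
\]
are governed by the arithmetic of $\Q(\sqrt6)$, and Cohen \cite{Co} recognized them as coefficients of a Maass form. Lovejoy and Osburn \cite{LO} found twelve double sums $L_1,\dots,L_{12}$ that count ideals in $\Q(\sqrt2)$, $\Q(\sqrt3)$, and $\Q(\sqrt6)$. Bringmann and Nazaroglu \cite{BN} attached Maass forms to these sums and deduced that they give quantum modular forms.

Such series closely resemble modular forms of weight one. They are built from Euler products of degree two, which come from Galois representations. The difference is that the representations are \emph{even}, so that complex conjugation has determinant $1$, while those of holomorphic forms are \emph{odd}. Over the complex numbers this sign is reflected in the period functions that obstruct modularity. These say nothing about congruences, and modulo $2$ the difference can indeed disappear. For example, an identity of Euler gives
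\[
q\,\sigma\!\left(q^{24}\right)\equiv q\prod_{n\ge1}\left(1-q^{24n}\right)\pmod 2 .
\]
It is then natural to ask whether any modularity survives modulo an odd prime.

We study this question for a very weak notion of modularity. Throughout, $p$ is an odd prime, $k:=\overline\F_p$, and $j=q^{-1}+744+\cdots\in k((q))$. We call a series \emph{$j$-algebraic} if it is algebraic over $k(j)$. The Hasse invariant has $q$-expansion $1$, so the reduction of the discriminant $\Delta$ is $j$-algebraic. Hence so is the reduction, whenever it exists, of every meromorphic modular form of rational weight on any subgroup of finite index in $\SL_2(\Z)$, congruence or not. The class also contains functions on wildly ramified covers of the $j$-line. On the other hand, Voloch \cite{Vo} proved that $q$ itself is not $j$-algebraic.

Let $\rho:\Gal(\overline\Q/\Q)\to\GL_d(k)$ be continuous, and let $S$ be a finite set of primes containing $p$ and the ramified primes. We define $F_\rho:=\sum_{n\ge1}a_\rho(n)q^n$ by the formal identity
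\[
\sum_{n\ge1}a_\rho(n)n^{-s}=\prod_{\ell\notin S}\det\left(1-\rho(\Frob_\ell)\ell^{-s}\right)^{-1}.
\]

\begin{thm}\label{thm:galois}
Suppose that $\tr\rho$ is not identically zero (which is automatic if $p\nmid d$). Then $F_\rho$ is $j$-algebraic if and only if $d=2$ and $\rho$ is odd.
\end{thm}

The ``if'' part comes from Serre's modularity conjecture, proved by Khare and Wintenberger \cite{KW}. It is classical that the representation of a congruence eigenform is odd. The new point is that no finite cover of the $j$-line carries any other $F_\rho$.

We deduce this from a converse theorem in which no Galois representation is given in advance. We say that $f=\sum_{n\ge1}a(n)q^n\in k[[q]]$ is \emph{multiplicative at $\ell$ with Euler factor} $\cE_\ell(X)=1+\sum_{i\ge1}\alpha_{\ell,i}X^i$ if
\[
a\!\left(\ell^in\right)=\alpha_{\ell,i}\,a(n)\qquad\text{for all } i\ge1 \text{ and } \ell\nmid n .
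\]

\begin{thm}\label{thm:converse}
Let $P$ be a set of primes of positive Dirichlet density. Let $f\in qk[[q]]$ be nonzero and multiplicative at every $\ell\in P$, with $\alpha_{\ell,1}\ne0$. If $f$ is $j$-algebraic, then there are a continuous odd representation $\rho:\Gal(\overline\Q/\Q)\to\GL_2(k)$ and scalars $\varepsilon_\ell\in k^\times$ such that
\[
\cE_\ell(X)=\det\left(1-\varepsilon_\ell\,\rho(\Frob_\ell)X\right)^{-1}
\]
for all but finitely many $\ell\in P$.
\end{thm}

The example $\sum_{n\ge1}q^{n^2}$ shows that the condition $\alpha_{\ell,1}\neq0$ cannot be dropped. The theorem shows at once that the generating series of the M\"obius and Liouville functions are not $j$-algebraic. It also answers the question above for all real-quadratic fields.

Let $\cO$ be the ring of integers of such a field. Let $\varphi_+,\varphi_-:\cO\to k$ be periodic modulo a positive integer and invariant under a subgroup $U$ of finite index in the units of norm one. We set
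\begin{equation}\label{eq:theta}
\vartheta_{\varphi_+,\varphi_-}:=\sum_{\substack{x\in\cO/U\\ \mathrm N(x)>0}}\varphi_+(x)q^{\mathrm N(x)}+\sum_{\substack{x\in\cO/U\\ \mathrm N(x)<0}}\varphi_-(x)q^{-\mathrm N(x)} .
\end{equation}

\begin{thm}\label{thm:quadratic}
No nonzero series of the form \eqref{eq:theta} is $j$-algebraic. In particular, for every odd prime $p$, the reductions of $q\sigma(q^{24})$ and of the twelve normalized Lovejoy--Osburn series in \eqref{eq:twelve} are transcendental over the field generated by all modular forms modulo $p$.
\end{thm}

\begin{rem}
We expect that the $\varepsilon_\ell$ in Theorem \ref{thm:converse} can be taken to be $1$, but we do not prove this, and it is not needed for the other two theorems. Our results concern one series at a time. They do not give the algebraic independence of several series.
\end{rem}

There are two close precedents. Over $\F_p(q)$ in place of $k(j)$, algebraic series correspond to automatic sequences by Christol's theorem. The multiplicative ones were described by Klurman and Kurlberg \cite{KK} and by Konieczny \cite{Ko}, confirming a conjecture of Bell, Bruin, and Coons \cite{BBC}. In characteristic zero, Hecke operators on noncongruence forms are controlled by an argument of Serre (see \cite{Th,Be}), which combines amalgams with the congruence subgroup property of $\SL_2(\Z[1/\ell])$. That argument also enters the proof of the unbounded denominators conjecture \cite{CDT}. It depends on complex uniformization and therefore does not reach wild covers.

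Our proof starts, in the spirit of Serre's argument, by showing that the composition factors of the Galois module generated by $f$ are invariant under $\SL_2(\Q_\ell)$. In characteristic $p$ this leaves a unipotent part. We remove it by differentiation, using a nonvanishing property of Kloosterman sums modulo $p$. The resulting function lives on a cover to which the Hecke correspondences lift. We do not classify these covers. Instead we restrict to the supersingular points, as Serre did for modular forms in \cite{Se}. This gives an eigenfunction for an arithmetic subgroup of a definite quaternion algebra. Since a positive proportion of the primes is inverted, theorems of Prasad and Rapinchuk \cite{PR,Ra} show that this is a congruence subgroup.

In Section \ref{sec:stable} we study extensions of the modular function field with an action of $\SL_2(\Q_\ell)$. In Section \ref{sec:mult} we place a derivative of $f$ in such an extension and compute its Hecke eigenvalues. Section \ref{sec:ss} treats the supersingular points and proves Theorem \ref{thm:converse}. Theorems \ref{thm:galois} and \ref{thm:quadratic} are proved in Sections \ref{sec:galois} and \ref{sec:quadratic}.

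\section{Modular Functions and Stable Extensions}\label{sec:stable}

\subsection{The modular function field}

We work in the algebraically closed field of Hahn series $\sum_{r\in\Q}c_rq^r$ with $c_r\in k$ and well-ordered support. Let $\Omega$ be the separable closure of $k(j)$ in this field. Since $k((q))=k((1/j))$ is separable over $k(j)$, every $j$-algebraic element of $k((q))$ lies in $\Omega$. We write $\theta:=q\frac d{dq}$ and extend it to $\Omega$ as the derivation $(\theta j)\frac{d}{dj}$.

For $p\nmid N$, the Tate curve embeds the function field $\cL_N$ of the connected modular curve $X(N)$ over $k$ into $\Omega$. Let $\cL:=\bigcup_{p\nmid N}\cL_N$, and let $\A$ be the ring of finite adeles away from $p$. For a prime $\ell\ne p$, a character $\psi:\Q_\ell\to k^\times$ with kernel $\Z_\ell$, and $\beta\in\Q_\ell$, we define automorphisms of the Hahn field by
\[
u(\beta):q^r\mapsto\psi(r\beta)q^r\qquad\text{and}\qquad V=V_\ell:q^r\mapsto q^{\ell r}.
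\]
We use the following standard consequences of the moduli interpretation and of Igusa's irreducibility theorem (see \cite{Ig,KM,Se}).

\begin{itemize}
\item[(M1)] The group $\SL_2(\A)$ acts on $\cL$ by prime-to-$p$ isogenies, with kernel $\{\pm1\}$. The fixed field of the principal congruence subgroup $K(N)\subset\prod_{\ell\ne p}\SL_2(\Z_\ell)$ is $\cL_N$. For $N\ge3$ the extension $\cL/\cL_N$ has group $K(N)$ and is unramified away from the cusps.
\item[(M2)] For a suitable $\psi$, the map $u(\beta)$ acts on $\cL$ as $\pmat{1&\beta\\0&1}\in\SL_2(\Q_\ell)$. The map $V_\ell$ preserves $\cL$, and it acts on $\SL_2(\A)$ by conjugation with $\diag(\ell^{-1},1)$.
\item[(M3)] The group $\SL_2(\A)$ permutes the supersingular places of $\cL$. Let $B$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and let $B^1$ be its group of elements of reduced norm one. Each supersingular place gives, through the Tate modules, an isomorphism $B\otimes\A\cong M_2(\A)$. The group $B^1$ then fixes this place and acts on its cotangent line through a finite quotient.
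\end{itemize}

We put
\[
G_\ell:=\SL_2(\Q_\ell),\qquad K_0:=\SL_2(\Z_\ell),\qquad K_i:=V^iK_0V^{-i},\qquad \omega:=\pmat{0&-1/\ell\\ \ell&0}.
\]
Then $\pmat{1&\beta\\0&1}\in K_i$ exactly if $\beta\in\ell^{-i}\Z_\ell$. Also $\omega\in K_1$ and $\omega K_0\omega^{-1}=K_2$. Recall that each $K_i$ is a maximal subgroup of $G_\ell$, and that $G_\ell$ is the amalgam of $K_0$ and $K_1$ over their intersection. Being generated by divisible subgroups, $G_\ell$ has no nontrivial finite quotient.

\subsection{Stable extensions}

\begin{defn}
A finite Galois extension $M\subset\Omega$ of $\cL$ is \emph{$\ell$-stable} if every element of $G_\ell$ extends to an automorphism of $M$.
\end{defn}

Composita of $\ell$-stable extensions are $\ell$-stable. By (M2), so are their images under $V_{\ell'}^{\pm1}$ for any prime $\ell'\ne p$.

Let $M$ be $\ell$-stable with group $H:=\Gal(M/\cL)$. Let $C$ be the group of automorphisms of $M$ that lie over $G_\ell$ and commute with $H$.

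\begin{lem}\label{lem:sub}
The map $C\to G_\ell$ is onto, and its kernel is the center $Z(H)$. Every subextension of $M$ that is Galois over $\cL$ is $\ell$-stable.
\end{lem}

\begin{proof}
The outer action of $G_\ell$ on the finite group $H$ is trivial, which gives the first claim. The second follows because $C$ normalizes every subgroup of $H$.
\end{proof}

This central extension need not split, as is familiar from forms of half-integral weight. We next isolate the obstruction. Suppose that $\ell\ge5$ and $\ell\nmid|H|$. The group $K_i$ is an extension of $\SL_2(\F_\ell)$ by a pro-$\ell$ group, and $\SL_2(\F_\ell)$ is perfect with trivial Schur multiplier. Hence the continuous cohomology groups $H^1(K_i,Z(H))$ and $H^2(K_i,Z(H))$ vanish. The preimage of $K_i$ in $C$ is profinite, so $K_i$ has a unique continuous lift $\wt K_i\subset C$.

The divisible group $u(\Q_\ell)$ centralizes $H$, and it is the only homomorphic lift to $C$ of the upper unipotent subgroup. Thus an element of $C$ over $\diag(y,y^{-1})$ conjugates $u(\beta)$ to $u(y^2\beta)$. Since $\ell\nmid|H|$, we also have $u(\ell^{-i}\Z_\ell)\subset\wt K_i$.

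For $y\in\Z_\ell^\times$, let $t_i(y)\in\wt K_i$ be the lift of $\diag(y,y^{-1})$, and set
\[
z(y):=t_0(y)t_1(y)^{-1}\in Z(H).
\]
Let $Z_\ell$ be the group generated by the $z(y)$, and let $C_\ell$ be the group generated by $\wt K_0$ and $\wt K_1$.

\begin{lem}\label{lem:lift}
The group $C_\ell$ is perfect and equals $[C,C]$. It contains all $\wt K_i$ and $u(\Q_\ell)$, and we have $C_\ell\cap H=Z_\ell$ and $C_\ell/Z_\ell\cong G_\ell$.

The groups $\wt K_i$, $C_\ell$, and $Z_\ell$ restrict onto the corresponding groups of any Galois subextension. Conjugation by $V$ carries them to the groups $\wt K_{i+1}$, $C_\ell$, and $Z_\ell$ of $VM$.
\end{lem}

\begin{proof}
On $K_0\cap K_1$ the two lifts differ by a continuous homomorphism to $Z(H)$. This homomorphism is trivial on the pro-$\ell$ radical, so its image is $Z_\ell$. The amalgam therefore gives a section $G_\ell\to C/Z_\ell$ with image $C_\ell/Z_\ell$. The groups $\wt K_i$ are perfect and $C=Z(H)C_\ell$, so $C_\ell$ is perfect and equals $[C,C]$. The remaining claims follow from this description and from the uniqueness of the lifts.
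\end{proof}

In particular, $G_\ell$ acts on the $Z_\ell$-fixed vectors of any $k$-linear representation of $C$.

\subsection{Frequencies}

Let $v$ be a vector in a $k$-linear representation of $C$ or $G_\ell$ that is fixed by $u(\Z_\ell)$. For $w\in\Z_\ell$ and $\nu\ge1$ we define
\[
\pi^{(\nu)}_wv:=\ell^{-\nu}\sum_{\beta\in\ell^{-\nu}\Z_\ell/\Z_\ell}\psi(-w\beta)u(\beta)v .
\]
Then $v$ is the sum of these components over $w\bmod\ell^\nu$. We call $w$ a \emph{frequency} of $v$ modulo $\ell^\nu$ if $\pi_w^{(\nu)}v\ne0$. On a series with $\ell$-integral exponents, the same formula selects the exponents congruent to $w$ modulo $\ell^\nu$.

The element $t_i(y)$ multiplies frequencies by $y^{-2}$. Hence \emph{if $v$ is fixed by $\wt K_i$ with $i\geq0$, then its set of frequencies is invariant under multiplication by squares of units.}

The next lemma uses that $p$ is odd.

\begin{lem}\label{lem:kloosterman}
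Let $\ell\geq5$, and let $v$ be a $K_0$-fixed vector in a $k$-linear representation of $G_\ell$. If some $w_0\in\F_\ell^\times$ is not a frequency of $v$ modulo $\ell$, then $v$ is fixed by $G_\ell$.
\end{lem}

\begin{proof}
Identify $K_1/(K_0\cap K_1)$ with $\mathbb P^1(\F_\ell)$ in such a way that the trivial coset is $0$, that $u(b/\ell)$ is translation by $b$, and that $\omega$ is $b\mapsto-1/b$. Let $v_b$ be the corresponding translates of $v$, and put $e(b):=\psi(b/\ell)$. For $y\in\F_\ell^\times$ the class $w_0y^2$ is not a frequency, so $\sum_{b\in\F_\ell}e(-w_0y^2b)v_b=0$. Applying $\omega$ gives
\[
v_\infty+\sum_{b\in\F_\ell^\times}e\!\left(-w_0y^2b\right)v_{-1/b}=0 .
\]
Now let $w_0w$ be a nonsquare. We have $\pi^{(1)}_wv_\infty=0$ and $\pi^{(1)}_wv_b=e(wb)\pi^{(1)}_wv$. Applying $\pi_w^{(1)}$ and replacing $b$ by $b/y$, we obtain
\[
\Bigg(\sum_{s\in\F_\ell}\kappa(s)e(-ys)\Bigg)\pi^{(1)}_wv=0,\qquad\text{where } \kappa(s):=\#\left\{b\in\F_\ell^\times:w_0b+\tfrac wb=s\right\}.
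\]
The discriminant $s^2-4w_0w$ never vanishes, so $\kappa(s)\in\{0,2\}$. Both values occur because $\sum_s\kappa(s)=\ell-1$. Thus $\kappa$ is nonconstant modulo $p$, and the sum in parentheses is nonzero for some $y\ne0$. Hence $\pi_w^{(1)}v=0$.

So $0$ is the only possible frequency of $v$ modulo $\ell$, which means that $v$ is fixed by $u(\ell^{-1}\Z_\ell)$. The maximality of $K_0$ finishes the proof.
\end{proof}

\section{Multiplicative Series}\label{sec:mult}

In this section $f$ and $P$ are as in Theorem \ref{thm:converse}, with $p\notin P$, and $f$ is $j$-algebraic. We may assume that $\theta f\ne0$. Indeed, replacing a $p$-th power by its root changes all Euler factors by one automorphism of $k$, which does not affect the theorem. Then every $\theta^if$ is nonzero and satisfies the same hypotheses, with Euler factors $\cE_\ell(\ell^iX)$.

Writing $\alpha:=\alpha_{\ell,1}$, multiplicativity at $\ell$ gives
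\begin{equation}\label{eq:mult}
\pi^{(2)}_{\ell t}(f-\alpha Vf)=0\qquad\text{for all } t\in\Z_\ell^\times .
\end{equation}

The series $\theta j$ is a meromorphic modular form of weight two. Dividing by the Hasse invariant shows that $(\theta j)^{(p-1)/2}\in k(j)$. We can thus choose a finite Galois extension $E_0\subset\Omega$ of $k(j)$ that contains $f$ and $\theta j$. After enlarging it, we have $E_0\cap\cL=\cL_N$ for some $N\ge3$. For $E:=E_0\cL$ this gives
\begin{equation}\label{eq:product}
\Gal(E/\cL_N)=\Gal(E/\cL)\times K(N),\qquad\text{where } K(N)=\Gal(E/E_0).
\end{equation}

We call an extension \emph{stable} if it is $\ell$-stable for all but finitely many $\ell\in P$. Let $M$ be the largest stable subextension of $E/\cL$. After discarding finitely many primes, we may assume for all $\ell\in P$ that
\[
\ell\ge7,\qquad \ell\nmid N\,[E_0:k(j)],\qquad\text{and}\qquad M\text{ is $\ell$-stable}.
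\]
Then $u(\Z_\ell)$ acts trivially on $E_0$, so elements of $E_0$ have $\ell$-integral exponents. Moreover, the lift $\wt K_0$ for $M$ is the restriction of the subgroup $K_0\subset K(N)$ in \eqref{eq:product}.

\subsection{Reduction to a stable extension}

Let $I$ be the augmentation ideal of the group ring $k[\Gal(\Omega/M)]$.

\begin{lem}\label{lem:unipotent}
We have $\theta j\in M$, and $I^{m+1}f=0$ for some $m\ge0$.
\end{lem}

\begin{proof}
The Kummer extension $\cL(\theta j)$ is preserved by $K_0$ because of \eqref{eq:product}. It is preserved by $V$ since $V(\theta j)/\theta j=\ell^{-1}\,d(Vj)/dj\in\cL$. So it is also preserved by $K_1$, and hence it is stable.

Let $W$ be the $k$-span of the conjugates of $f$ over $\cL$. Let $\Sigma$ be the set of isomorphism classes of its composition factors as a $\Gal(\Omega/\cL)$-module. Automorphisms of $\cL$ act on isomorphism classes of such modules, and $K_0$ fixes every element of $\Sigma$ by \eqref{eq:product}.

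Equation \eqref{eq:mult} writes $f$ as a linear combination of series $gf$, where either $g=u(\beta)$ with $\beta\notin\Z_\ell$, or $g=u(\beta)V$. Hence $W\subset\sum_ggW$, and every $\xi\in\Sigma$ lies in $g\Sigma$ for one of these $g$. So $\xi$ is fixed by both $K_0$ and $gK_0g^{-1}$. These are distinct maximal subgroups, and therefore $\xi$ is fixed by $G_\ell$. The field cut out by $\Sigma$ is thus stable and lies in $M$. This says that $\Gal(\Omega/M)$ acts unipotently on $W$.
\end{proof}

The following proposition is the main step in removing the unipotent part.

\begin{prop}\label{prop:depth}
If $m\ge1$ and $I^{m+1}f=0$, then $I^mf\subset k$.
\end{prop}

\begin{proof}
For a finite Galois extension $M'$ of $\cL$, let $\cT_{M'}$ be the space of locally constant maps $\Gal(\Omega/M')^m\to k$ that are additive in each variable. An automorphism $g$ of $\Omega$ that preserves $\cL$ maps $\cT_{M'}$ to $\cT_{gM'}$ by
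\[
(g\phi)(\gamma_1,\dots,\gamma_m):=\phi\left(g^{-1}\gamma_1g,\dots,g^{-1}\gamma_mg\right).
\]
This map depends only on the restriction of $g$ to $M'$. Since $I^{m+1}f=0$, we can define $\phi_r\in\cT_M$ by
\[
(\gamma_1-1)\cdots(\gamma_m-1)f=:\sum_{r\in\Q}\phi_r(\gamma_1,\dots,\gamma_m)q^r .
\]
The left-hand side lies in $E_0$, so only $\ell$-integral $r$ occur for $\ell\in P$. Each $\phi_r$ factors through $\Gal(E/M)^m$. By \eqref{eq:product}, $\phi_r$ is therefore fixed by $\wt K_0$, and $V\phi_r$ is fixed by $\wt K_1$.

Suppose for a contradiction that $\phi_r\ne0$ for some $r\ne0$. Let $\ell\in P$ be such that $r\in\Z_\ell^\times$, which excludes only finitely many primes. The field $M':=M\cdot VM$ is stable and $\ell$-stable, and its degree over $\cL$ is prime to $\ell$. By Lemma \ref{lem:sub} and the maximality of $M$,
\begin{equation}\label{eq:intersections}
E\cap M'=M\qquad\text{and}\qquad VE\cap M'=VM .
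\end{equation}
If $g$ is $u(\beta)$ or $u(\beta)V$, then $gM\subset M'$. So for $\gamma_i\in\Gal(\Omega/M')$ we have
\[
(\gamma_1-1)\cdots(\gamma_m-1)gf=\sum_s(g\phi_s)(\gamma_1,\dots,\gamma_m)\,g(q^s).
\]
Inserting this into \eqref{eq:mult} gives, for $t\in\Z_\ell^\times$, the identity
\begin{equation}\label{eq:twovariable}
\sum_s\left(\pi^{(2)}_{\ell t-s}\phi_s\right)q^s=\alpha\sum_s\left(\pi^{(2)}_{\ell t-\ell s}V\phi_s\right)q^{\ell s}
\end{equation}
with coefficients in $\cT_{M'}$.

We first compare the coefficients of $q^{\ell r}$. They show that $\delta:=\phi_{\ell r}-\alpha V\phi_r\in\cT_{M'}$ has no frequency $\ell w$ modulo $\ell^2$ with $w\not\equiv-r\pmod\ell$. For $y\in\Z_\ell^\times$ we have
\[
(t_0(y)-1)\delta=-\alpha\,(z(y)-1)V\phi_r .
\]
The right-hand side is fixed by $\wt K_1$. So all its frequencies modulo $\ell^2$ have the form $\ell w$, and the set of these $w$ is invariant under squares. By the left-hand side, only the two nonzero classes $w\equiv-r$ and $w\equiv-y^{-2}r$ are possible. Since $\frac{\ell-1}2\ge3$, there are no frequencies at all.

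As $\alpha\ne0$, the group $Z_\ell$ therefore fixes $V\phi_r$ in $\cT_{M'}$. By \eqref{eq:intersections}, restriction to $\Gal(\Omega/M')$ is injective on maps that factor through $\Gal(VE/VM)^m$. Hence $Z_\ell$ fixes $V\phi_r$ in $\cT_{VM}$. By Lemma \ref{lem:lift}, $Z_\ell$ then fixes $\phi_r$ in $\cT_M$, and so also in $\cT_{M'}$.

We next compare the coefficients of $q^r$ in \eqref{eq:twovariable}. The right-hand side does not contribute, because $r/\ell$ is not $\ell$-integral. So no class $\ell t-r$ with $t\in\Z_\ell^\times$ is a frequency of $\phi_r\in\cT_{M'}$ modulo $\ell^2$. Neither is $-r$, since $-r/(\ell-r)$ is the square of a unit. Thus $-r$ is not a frequency modulo $\ell$. By Lemma \ref{lem:kloosterman}, $\phi_r\in\cT_{M'}$ is fixed by $C_\ell$.

Finally, let $E'$ be the fixed field of the group
\[
\left\{\gamma\in\Gal(\Omega/M):(h\phi_r)(\gamma,\cdot,\dots,\cdot)=0\text{ for all }h\in\Gal(M/\cL)\right\}.
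\]
This field is Galois over $\cL$, is independent of $\ell$, and satisfies $M\subsetneq E'\subset E$. By \eqref{eq:intersections}, the same construction over $M'$ produces $E'M'$. The automorphisms of $M'$ lying over $G_\ell$ form the group $\Gal(M'/\cL)\,C_\ell$, which permutes the vectors $h\phi_r\in\cT_{M'}$. So $E'M'$ is $\ell$-stable, and by Lemma \ref{lem:sub} so is $E'$. This holds for all but finitely many $\ell\in P$, contradicting the maximality of $M$.
\end{proof}

\begin{cor}\label{cor:derivative}
We have $\theta^mf\in M\cap E_0$ for some $m\ge0$.
\end{cor}

\begin{proof}
Since $\theta j\in M\cap E_0$, the derivation $\theta$ preserves $E_0$ and commutes with $\Gal(\Omega/M)$. If $I^{m+1}f=0$ with $m\ge1$, then Proposition \ref{prop:depth} gives $I^m\theta f=0$. The proposition applies to $\theta f$ with the same fields $E_0$ and $M$. Starting from Lemma \ref{lem:unipotent}, we thus reach $I\theta^mf=0$.
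\end{proof}

\subsection{The Hecke eigenvalues}

For $|i-i'|=1$, let $\Tr_{i,i'}$ be the map from $K_i$-fixed to $K_{i'}$-fixed vectors given by summing over $K_{i'}/(K_i\cap K_{i'})$. We use the Hecke operator
\[
\TT_\ell:=\Tr_{1,0}\Tr_{0,1}=\ell+1+\left[K_0\diag\left(\ell,\ell^{-1}\right)K_0\right].
\]

\begin{prop}\label{prop:hecke}
Suppose that $f\in M$, and let $\ell\in P$. Then $\cE_\ell(X)=(1-\alpha X+cX^2)^{-1}$ for some $c\in k^\times$. The differential $df$ of $M/k$ is fixed by $Z_\ell$ and satisfies
\[
\TT_\ell\,df=\frac{\ell\alpha^2}{c}\,df .
\]
\end{prop}

\begin{proof}
Let $M':=M\cdot VM\cdot V^2M$, and let $v\neq0$ be the class of $f$ in the vector space $M'/k$. We repeatedly use the following observation.
\begin{equation}\label{eq:vanishing}
\text{An element of $M'/k$ that is fixed by $\wt K_i$ and by $u(\ell^{-i-1}\Z_\ell)$ is zero.}
\end{equation}
Indeed, its stabilizer in $C$ maps onto $G_\ell$ by the maximality of $K_i$. Conjugating by lifts of diagonal matrices shows that the stabilizer contains $u(\Q_\ell)$. This forces the coefficient of every $q^r$ with $r\ne0$ to vanish.

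By \eqref{eq:mult}, the vector $(t_0(y)-1)(v-\alpha Vv)=-\alpha(z(y)-1)Vv$ has no frequency $\ell t$ modulo $\ell^2$ with $t$ a unit. It is fixed by $\wt K_1$, so its only possible frequency is $0$, and it vanishes by \eqref{eq:vanishing}. By Lemma \ref{lem:lift}, the vectors $v$, $Vv$, and $V^2v$ are all fixed by $Z_\ell$. Thus $G_\ell$ acts on them.

Write $f=\sum_n a(n)q^n$. The elements $u(b/\ell)$ for $b\bmod\ell$, together with $\omega$, represent the cosets in $K_1/(K_0\cap K_1)$. Hence
\[
\Tr_{0,1}v-\ell\alpha Vv=\omega v+\ell\left(\pi_0^{(1)}v-\alpha Vv\right)=\omega v+\ell\sum_{n\ge1}\left(a\!\left(\ell^2n\right)-\alpha a(\ell n)\right)q^{\ell^2n}.
\]
The left-hand side is fixed by $K_1$, and the right-hand side is fixed by $u(\ell^{-2}\Z_\ell)$. So both sides vanish by \eqref{eq:vanishing}.

Put $c:=\alpha^2-\alpha_{\ell,2}$. For $\ell\nmid n$ we have $a(\ell^2n)-\alpha a(\ell n)=-ca(n)$. Therefore $\omega v-\ell cV^2v$ involves only exponents divisible by $\ell^3$. It is fixed by $K_2$, so it vanishes as well. We have shown that
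\begin{equation}\label{eq:traces}
\Tr_{0,1}v=\ell\alpha Vv\qquad\text{and}\qquad\omega v=\ell cV^2v .
\end{equation}
The second identity gives $c\ne0$. It also gives $a(\ell^2n)-\alpha a(\ell n)+ca(n)=0$ for all $n$, which determines $\cE_\ell$.

Applying $V$ to the first identity in \eqref{eq:traces} yields $\Tr_{1,2}Vv=\ell\alpha V^2v=\frac\alpha c\,\omega v$. Applying $\omega^{-1}\in K_1$ then yields $\Tr_{1,0}Vv=\frac\alpha cv$. Thus $\TT_\ell v=\frac{\ell\alpha^2}cv$, and we finish by taking differentials.
\end{proof}

\section{Supersingular Points}\label{sec:ss}

We need the congruence subgroup property in the following form. Let $\A_f$ be the ring of all finite adeles, and let $G_P\subset\SL_2(\A)$ be the restricted product of the $G_\ell$ for $\ell\in P$. A subgroup of $B^1$ is \emph{$P$-arithmetic} if it is commensurable with the group of norm-one elements of $R[\ell^{-1}:\ell\in P]$ for an order $R\subset B$.

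\begin{thm}[Prasad--Rapinchuk, Rapinchuk]\label{thm:csp}
Suppose that $P$ has positive Dirichlet density and that $p\notin P$. Then every $P$-arithmetic subgroup of $B^1$ contains $B^1\cap(G_P\times U')$ for some compact open subgroup $U'$ of the restricted product of the $(B\otimes\Q_\ell)^\times$ over all primes $\ell\notin P$.
\end{thm}

This is the main theorem of \cite{Ra}, applied to the inner form $B^1$ of $\SL_2$. It assumes the Margulis--Platonov conjecture, which is known for quaternion algebras \cite{Ma}. If $P$ contains all but finitely many primes of a Chebotarev class, then the result is already in \cite{PR}. That case suffices for Theorems \ref{thm:galois} and \ref{thm:quadratic}.

We keep the notation of Section \ref{sec:mult} and set $M_0:=M\cap E_0$ and $H:=\Gal(M/\cL)$. By \eqref{eq:product}, we have $M=M_0\cL$ and $\Gal(M/\cL_N)=H\times K(N)$ with $K(N)=\Gal(M/M_0)$.

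\begin{prop}\label{prop:ss}
Let $\eta\ne0$ be a differential of $M_0/k$. Suppose that for every $\ell\in P$ it is fixed by $Z_\ell$ and satisfies $\TT_\ell\eta=\lambda_\ell\eta$. Then there is a continuous odd representation $\rho:\Gal(\overline\Q/\Q)\to\GL_2(k)$ such that, for all but finitely many $\ell\in P$,
\[
\lambda_\ell=\ell\,\frac{(\tr\rho(\Frob_\ell))^2}{\det\rho(\Frob_\ell)} .
\]
\end{prop}

\begin{proof}
We first combine the actions at the different primes. Let $x$ be an element of $C_{\ell'}$ with $\ell'\ne\ell$, or an element of $K(N)$ with trivial component at $\ell$. Taking the commutator with $x$ defines a homomorphism $C_\ell\to Z(H)$, which is trivial because $C_\ell$ is perfect. So $x$ commutes with $C_\ell$.

Let $\wt\cA$ be the group of automorphisms of $M$ generated by $K(N)$ and the $C_\ell$ with $\ell\in P$. It maps onto $\cA:=G_PK(N)$, which acts faithfully on $\cL$ because $N\ge3$. By the commutation above, the kernel is the finite central subgroup generated by the $Z_\ell$. Hence $x\eta$ is defined for all $x\in\cA$.

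The places of $M$ over supersingular $j$-invariants are permuted by $\wt\cA$. By (M1) they are unramified over $M_0$, so they are discrete, and $\eta$ has only finitely many different orders at them. Let $\mu$ be the least of these orders, attained at a place $w$ with uniformizer $t$. For $x\in\cA$ we define $\varphi(x)\in k$ by the expansion
\[
x\eta=\left(\varphi(x)t^\mu+O\!\left(t^{\mu+1}\right)\right)dt
\]
at $w$. The function $\varphi$ is right invariant under $K(N)$. It satisfies $\varphi(1)\ne0$ and $\TT_\ell\varphi=\lambda_\ell\varphi$, where $G_\ell$ acts by right translation.

We embed $B^1$ in $\SL_2(\A)$ using the place of $\cL$ below $w$, as in (M3). The group $\Gamma:=B^1\cap\cA$ is $P$-arithmetic. Its preimage in $\wt\cA$ permutes the finitely many places of $M$ over this place of $\cL$, so a subgroup of finite index fixes $w$. That subgroup acts on the cotangent line at $w$ by a character. If $e$ is the ramification index of $w$ over $\cL$, then the $e$-th power of this character has finite image by (M3), and hence so does the character itself. Its kernel preserves the coefficient of $t^\mu dt$ in differentials of order at least $\mu$. So $\varphi$ is left invariant under a subgroup $\Gamma'$ of finite index in $\Gamma$.

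Choose $U'$ for $\Gamma'$ as in Theorem \ref{thm:csp}, and put $\mathcal U:=\prod_{\ell\in P}\GL_2(\Z_\ell)\times U'$. On the finite set
\[
\mathcal X:=B^\times\backslash(B\otimes\A_f)^\times/\mathcal U
\]
we define $\Phi(\gamma xh):=\varphi(x)$ for $\gamma\in B^\times$, $x\in G_P$, and $h\in\mathcal U$, and we let $\Phi:=0$ elsewhere. To see that this is well defined, suppose that $\gamma xh=x'\in G_P$. The reduced norm of $\gamma$ is a positive rational number and a unit at every prime, so it is $1$. Then $\gamma\in\Gamma'$ by the choice of $U'$, and the prime-to-$p$ part of $h$ lies in $K(N)$. Thus $\varphi(x')=\varphi(x)$.

Let $T_\ell$ and $S_\ell$ be the usual Hecke operators of $\diag(\ell,1)$ and $\diag(\ell,\ell)$ on functions on $\mathcal X$. Then $\TT_\ell=S_\ell^{-1}T_\ell^2$. The set $B^\times G_P\mathcal U$ is invariant under right translation by $G_P$, so $\TT_\ell\Phi=\lambda_\ell\Phi$. The common eigenspace of the $\TT_\ell$ is thus nonzero, and it contains a common eigenvector of the $T_\ell$ and $S_\ell$ for $\ell\in P$.

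By the Deligne--Serre lemma \cite[Lemme 6.11]{DS}, the eigenvalues of this vector lift to characteristic zero. They then belong to an automorphic representation of $B^\times$ that is trivial at infinity. Such a representation is either a character $\chi$ of finite order composed with the reduced norm, or it corresponds to a cusp form of weight two by Jacquet--Langlands \cite{JL}. In the first case let $\rho$ be the reduction of $\chi\oplus\chi\chi_{\mathrm{cyc}}$, with $\chi_{\mathrm{cyc}}$ the cyclotomic character. In the second case let $\rho$ be the mod $p$ representation of the cusp form. In both cases $\rho$ is odd, and $\rho(\Frob_\ell)$ has trace and determinant equal to the eigenvalues of $T_\ell$ and $\ell S_\ell$. This gives the formula for $\lambda_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
As in Section \ref{sec:mult}, we may assume that $\theta f\neq0$. Replacing $f$ by $\theta^mf$ only rescales the variable in each Euler factor, so by Corollary \ref{cor:derivative} we may also assume that $f\in M_0$. Proposition \ref{prop:hecke} gives $\cE_\ell(X)=(1-\alpha X+cX^2)^{-1}$, and it allows us to apply Proposition \ref{prop:ss} to $\eta=df\ne0$. We obtain an odd $\rho$ with
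\[
\frac{\alpha^2}c=\frac{(\tr\rho(\Frob_\ell))^2}{\det\rho(\Frob_\ell)}
\]
for all but finitely many $\ell\in P$. Since $\alpha\ne0$, we can take $\varepsilon_\ell:=\alpha/\tr\rho(\Frob_\ell)$.
\end{proof}

\section{Galois Representations}\label{sec:galois}

For a finite Galois extension $F/\Q$, let $P_\infty(F)$ be the set of unramified primes whose Frobenius class is that of complex conjugation. It has positive density by Chebotarev's theorem.

\begin{cor}\label{cor:parity}
Let $f\in qk[[q]]$ be nonzero. Suppose that $f$ is multiplicative with $\alpha_{\ell,1}\ne0$ at all but finitely many $\ell\in P_\infty(F)$. Then $f$ is not $j$-algebraic.
\end{cor}

\begin{proof}
Otherwise Theorem \ref{thm:converse} gives an odd $\rho$ with $\tr\rho(\Frob_\ell)\ne0$ for all but finitely many $\ell\in P_\infty(F)$. Let $F'$ be the compositum of $F$ with the field cut out by $\rho$. Complex conjugation has eigenvalues $1$ and $-1$ under $\rho$. So the trace vanishes on the infinite set $P_\infty(F')\subset P_\infty(F)$, a contradiction.
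\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Suppose that $F_\rho$ is $j$-algebraic. The primes $\ell\notin S$ with $\tr\rho(\Frob_\ell)\ne0$ have positive density. Applying Theorem \ref{thm:converse} to them and comparing degrees gives $d=2$. If $\rho$ were even, then complex conjugation would act as $\pm1$, with trace $\pm2\ne0$. This contradicts Corollary \ref{cor:parity} for the field cut out by $\rho$.

Conversely, let $d=2$ and let $\rho$ be odd. We may assume that $\rho$ is semisimple. If it is reducible, then it comes from an Eisenstein series of weight one. If it is irreducible, then by \cite{KW} it comes from a cuspidal eigenform. In both cases the level can be taken to involve only primes in $S$. Removing the terms whose index is divisible by a prime in $S$, we see that $F_\rho$ is the reduction of a modular form $h$ of some integral weight $\kappa$. The modular function $h^{12}/\Delta^\kappa$ is algebraic over $\overline\Q(j)$. We scale a polynomial relation so that its coefficients are integral, and one of them is a unit, at the chosen place over $p$. Reducing it shows that $F_\rho^{12}/\Delta^\kappa$, and hence $F_\rho$, is $j$-algebraic.
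\end{proof}

\section{The Functions $\sigma$ and $L_1$--$L_{12}$}\label{sec:quadratic}

The series \eqref{eq:theta} need not be multiplicative. To obtain one that is, we pair it with the series in which the two signs of the norm are interchanged, as Cohen \cite{Co} paired $\sigma$ with its companion $\sigma^*$. We use that the $j$-algebraic series form a field which, by (M2), is preserved by $u(\beta)$ and $V_\ell^{\pm1}$.

\begin{proof}[Proof of Theorem \ref{thm:quadratic}]
Write
\[
\vartheta:=\vartheta_{\varphi_+,\varphi_-}=\sum_{n\geq1}A(n)q^n\qquad\text{and}\qquad\vartheta^*:=\vartheta_{\varphi_-,\varphi_+}=\sum_{n\geq1}A^*(n)q^n .
\]
Let $m$ be a period of $\varphi_\pm$, and let $F$ be the narrow ray class field modulo $m$. It is Galois over $\Q$. A prime $\ell\in P_\infty(F)$ with $\ell\nmid mp$ splits in $\cO$, and the Artin symbol of a prime above it is complex conjugation at one real place. By class field theory, this prime has a generator $\lambda\equiv1\pmod m$ that is negative at exactly one real place. With $\lambda'$ the conjugate of $\lambda$, we thus have $\lambda\lambda'=-\ell$.

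For $\ell\nmid n$, an element $x\in\cO$ with $|\mathrm N(x)|=\ell^in$ is uniquely of the form $\lambda^a\lambda'^{\,i-a}y$ with $0\le a\le i$ and $|\mathrm N(y)|=n$. Here $x\equiv y\pmod m$, and the signs of the two norms differ by $(-1)^i$. Therefore
\[
A\!\left(\ell^in\right)=\begin{cases}(i+1)A(n)&\text{if $i$ is even},\\ (i+1)A^*(n)&\text{if $i$ is odd},\end{cases}
\]
and the same holds with $A$ and $A^*$ interchanged. It follows that $\vartheta\pm\vartheta^*$ is multiplicative at $\ell$ with Euler factor $(1\mp X)^{-2}$, and that
\[
V^{-1}\pi_0^{(1)}\vartheta+V\vartheta=2\vartheta^* .
\]
If $\vartheta$ is $j$-algebraic, then the last identity shows that both series $\vartheta\pm\vartheta^*$ are $j$-algebraic. By Corollary \ref{cor:parity} both vanish, and so $\vartheta=0$.

It remains to identify the examples. By \cite{ADH}, the coefficient of $q^n$ in $q\sigma(q^{24})$, for $n\equiv1\pmod{24}$, counts the elements $a+b\sqrt6$ of norm $n$ up to units. The weight is $1$ if $a+3b\equiv\pm1\pmod{12}$ and $-1$ if $a+3b\equiv\pm5\pmod{12}$. So this series has the form \eqref{eq:theta}, and its leading coefficient is $1$.

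The normalized Lovejoy--Osburn series are
\begin{equation}\label{eq:twelve}
\begin{array}{llll}
q^{-17}L_1(q^{32}),\quad&q^{7}L_2(q^{32}),&q^{-33}L_3(q^{32}),\quad&q^{-9}L_4(q^{32}),\\[3pt]
q^{-2}L_5(q^{2}),&q^{-1}L_6(q^{2}),&qL_7(q^{6}),&q^{-2}L_8(q^{6}),\\[3pt]
q^{-9}L_9(q^{16}),&q^{-17}L_{10}(q^{16}),\quad&q^{5}L_{11}(q^{48}),&q^{-19}L_{12}(q^{48}).
\end{array}
\end{equation}
By Theorems 1.1--1.3 of \cite{LO}, each of them is $\frac12$, $1$, or $2$ times the sum of $q^{\mathrm N(\mathfrak a)}$ over the ideals $\mathfrak a$ whose norm lies in a fixed residue class. The three rows belong to $\Q(\sqrt2)$, $\Q(\sqrt3)$, and $\Q(\sqrt6)$. For $L_5$ and $L_6$, only ideals with a generator of negative norm are counted.

These fields have class number one. In the first, every nonzero ideal has a generator of positive norm, which is unique up to units of norm one. In the other two, all units have norm one. Hence the series in \eqref{eq:twelve} have the form \eqref{eq:theta}. Their leading coefficients, row by row, are
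\[
1,1,1,1;\qquad 2,2,1,1;\qquad 2,2,1,1,
\]
so none of them vanishes modulo an odd prime.
\end{proof}

\end{document}
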